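\documentclass[a4paper,12pt,reqno,oneside]{amsart}
\usepackage[utf8]{inputenc}
\usepackage{amsthm,amssymb,mathtools,hyperref}

\title[Tensor tomography in non-smooth geometry]{Tensor tomography and the non-abelian X-ray transform in non-smooth geometry}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}

\DeclareMathOperator{\supp}{supp}
\DeclareMathOperator{\Op}{Op}
\DeclareMathOperator{\Id}{Id}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\re}{Re}
\DeclareMathOperator{\im}{Im}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathcal{A}}
\newcommand{\B}{\mathcal{B}}
\newcommand{\HH}{\mathcal{H}}
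\newcommand{\der}{\mathrm{d}}
\newcommand{\eps}{\varepsilon}
\newcommand{\abs}[1]{\lvert#1\rvert}
\newcommand{\norm}[1]{\lVert#1\rVert}
\newcommand{\ip}[2]{\langle#1,#2\rangle}

\begin{document}

\begin{abstract}
We show that the geodesic X-ray transform of $L^2$ tensor fields of any order is solenoidally injective on every simple manifold with a $C^3$ metric, in every dimension. The transform may be attenuated by a connection and a Higgs field that are merely bounded and measurable. As a consequence, such a pair is determined up to gauge by its non-abelian X-ray transform. Only geodesics with one end in an arbitrarily small open part of the boundary are needed. The proof is a regularity argument for the transport equation, based on a weighted Pestov estimate with non-smooth symbols: an $L^2$ solution is shown to be in $H^1$, then analytic in the velocity, and finally a polynomial in the velocity.
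\end{abstract}

\maketitle

\section{Introduction}

We prove that on a simple manifold whose metric is only $C^3$, a square integrable tensor field with vanishing X-ray transform is a potential field. The dimension and the order of the tensor are arbitrary, and the transform may carry a matrix attenuation with bounded measurable coefficients (Theorem~\ref{thm:injective}). Our setting follows, and our argument resembles, that of Ilmavirta, Kykk\"anen and Lam~\cite{IKL} for scalar fields. An elliptic estimate that tolerates rough coefficients gives an element of the kernel a little extra regularity, and the gain is repeated until uniqueness is within reach. In~\cite{IKL} the gain is in the space variable, and it ends at a level set by the metric. Our iteration is in the velocity variable. However rough the transport equation is in space, its coefficients are polynomials in the velocity, so the iteration does not end.

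The outcome is a local regularity result (Theorem~\ref{thm:regularity}). Two difficulties shape its proof. First, with measurable coefficients the solution of the transport equation has no derivatives across the flow a priori, and the attenuation can never be differentiated. Second, a simple manifold need not carry a strictly convex function~\cite{Lam26}. We therefore work with hypersurfaces that are convex in one direction only, and only geodesics close to that direction are available.

\subsection{Main results}

Throughout, the dimension is $n\ge2$ and $X$ is the geodesic vector field. An \emph{attenuation} is a function $\A(x,v)=A_x(v)+\Phi(x)$ on the unit sphere bundle, where the one-form $A$ and the function $\Phi$ have coefficients in $L^\infty$ with values in $\C^{N\times N}$. A $\C^N$-valued function has \emph{degree $m$} if it is a polynomial of degree at most $m$ in $v$. The remaining notation is explained in section~\ref{sec:prelim}.

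\begin{theorem}
\label{thm:regularity}
Let $g$ be a $C^3$ metric and $\psi$ a $C^2$ function near a point $x_0$, with $\psi(x_0)=0$ and $\der\psi(x_0)\ne0$. Let $v_0$ be a unit vector at $x_0$ with $\der\psi(v_0)=0$ and $\nabla^2\psi(v_0,v_0)<0$. Suppose that $u\in L^2$ solves $(X+\A)u=f$ in a neighbourhood of the two points $(x_0,\pm v_0)$, where $f$ has degree $m\ge0$ and $L^2$ coefficients. Suppose that $u$ agrees with a function of degree $m-1$ in the part of this neighbourhood where $\psi<0$. Then near $(x_0,\pm v_0)$ it agrees with a function of degree $m-1$ with $H^1$ coefficients.
\end{theorem}

Every simple manifold can be swept out by hypersurfaces to which Theorem~\ref{thm:regularity} applies. This gives the kernel of the attenuated X-ray transform $I_\A$. In the next three statements $(M,g)$ is a simple manifold with $g\in C^3(M)$, and $\Sigma\subset\partial M$ is any non-empty open set. Geodesics are taken with both orientations.

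\begin{theorem}
\label{thm:injective}
Let $\A$ be an attenuation and let $f$ have degree $m\ge0$ and coefficients in $L^2(M)$. If $I_\A f(\gamma)=0$ for almost every geodesic $\gamma$ with an endpoint in $\Sigma$, then $f=(X+\A)p$, where $p$ has degree $m-1$ and coefficients in $H^1_0(M)$.
\end{theorem}

\begin{corollary}
\label{cor:tensor}
Suppose that a symmetric $m$-tensor field $f\in L^2(M)$ integrates to zero over almost every geodesic with an endpoint in $\Sigma$. Then $f$ is the symmetrized covariant derivative of an $(m-1)$-tensor field in $H^1_0(M)$. If $m=0$, then $f=0$.
\end{corollary}

\begin{corollary}
\label{cor:nonabelian}
Let $\A=A+\Phi$ and $\B=B+\Psi$ be attenuations whose non-abelian X-ray transforms agree on almost every geodesic with an endpoint in $\Sigma$. Then there is a Lipschitz map $U\colon M\to GL(N,\C)$ with $U|_{\partial M}=\Id$ such that
\[
B=U^{-1}\der U+U^{-1}AU
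\quad\text{and}\quad
\Psi=U^{-1}\Phi U.
\]
\end{corollary}

The number of derivatives required of the metric does not depend on $n$, $m$ or $N$. The third derivative is used in Lemmas~\ref{lma:analytic} and~\ref{lma:exposed}. We do not know whether the results hold for $C^{1,1}$ metrics, and we prove no stability estimate.

\subsection{Related results}

Solenoidal injectivity on simple manifolds is the basic question of tensor tomography~\cite{PSU14,PSUbook}. For smooth metrics it is classical for $m=0$ and $m=1$~\cite{Muk,AR}, and it was proved on surfaces for all $m$ in~\cite{PSU13}. The published results for $n\ge3$ and $m\ge2$ that we know of make a further assumption. It may be a curvature bound~\cite{PeSh}, analyticity or genericity~\cite{SU05}, or a strictly convex foliation~\cite{UV,SUV,HUZ}. The foliation condition does not follow from simplicity; see~\cite{Lam26} and the independent constructions mentioned there.

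The situation for matrix attenuations is similar. The Euclidean case was studied in~\cite{Nov}, and smooth attenuations on simple surfaces in~\cite{PSU12,PS20}. In higher dimensions there are results under a convexity condition~\cite{PSUZ} and in negative curvature~\cite{PS23}. These works all require regularity of the attenuation.

In non-smooth geometry, the X-ray transform is injective on Lipschitz functions for simple $C^{1,1}$ metrics~\cite{IK23}. It is injective on $L^2$ functions for simple $C^{n+8}$ metrics~\cite{IKL}, and this was improved for scalar $L^p$ functions in~\cite{KMS}. The result for tensor fields in~\cite{IK24} allows $C^{1,1}$ metrics, but it assumes non-positive curvature and $C^{1,1}$ fields. Theorem~\ref{thm:injective} has no curvature or convexity assumption beyond simplicity, and it asks for no derivatives of the field or of the attenuation.

\subsection{Acknowledgements}

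Besides the aim of first improving on $L^2$ regularity, as in~\cite{IKL}, we borrow the following ideas. Our energy estimate is a weighted form of the Pestov identity~\cite{PeSh}, and weights in the vertical frequency were used by Paternain and Salo~\cite{PS23}. Holomorphic extension in the velocity is familiar in two dimensions~\cite{Nov,PSU13}. Layer stripping from a local theorem is the method of~\cite{UV}, and cones of geodesics are used in the analytic support theorem of Krishnan and Stefanov~\cite{KS}. The absorption argument in Lemma~\ref{lma:analytic} is modelled on~\cite{Simon}, and the kernel in Lemma~\ref{lma:moments} is a version of Carleman's formula for analytic continuation. The reduction of Corollary~\ref{cor:nonabelian} to a linear problem is taken from~\cite{PSU12}.

\section{Preliminaries}
\label{sec:prelim}

This section fixes the geometric setting and the transforms. It also introduces the local form of the transport equation and the symbols used to study it.

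\subsection{Simple manifolds}

\begin{definition}
Let $M$ be a compact connected smooth manifold with smooth boundary and let $g$ be a $C^3$ metric on it. We call $(M,g)$ \emph{simple} if the boundary is strictly convex, every geodesic reaches the boundary in finite time, and there are no conjugate points.
\end{definition}

The geodesic flow of such a metric is $C^2$. Extend $M$ and $g$ across the boundary, let $\varrho$ be a smooth boundary defining function, and put $M_s=\{\varrho\ge-s\}$. We use the following facts from~\cite[Section~3.8]{PSUbook}, whose proofs apply at this regularity. For small $s>0$ the manifold $M_s$ is simple, and a geodesic of $M_s$ that leaves $M$ does not return to it. For $o\in\partial M_s$ the map $\exp_o$ is a $C^2$ diffeomorphism from its domain onto $M_s$.

\subsection{Function spaces}

A function of degree $m$ on the sphere bundle is the sum of two homogeneous polynomials in $v$, of degrees $m$ and $m-1$. Its coefficients are those of these two polynomials, and polynomials of negative degree are zero. Such a function is determined on a fibre by its values on any open part of the fibre.

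Let $d=n-1$. In local arguments the variables are $x=(t,y)\in\R\times\R^d$ and $\zeta\in\R^d$. The norm of $L^2(\R^n\times\R^d)$ is $\norm{\,\cdot\,}$, and $\HH^k=L^2(\R^n_x;H^k(\R^d_\zeta))$. We write $\hat U(x,\eta)=\int e^{-i\zeta\cdot\eta}U(x,\zeta)\,\der\zeta$ for the Fourier transform in $\zeta$ alone, and
\[
\Lambda=(\lambda^2+\abs\eta^2)^{1/2},
\]
where $\lambda\ge1$ is a parameter.

Given a compact subset of an open set, there are cut-off functions $\chi_\nu$, $\nu\ge1$, supported in the open set and equal to $1$ on the compact set, with $0\le\chi_\nu\le1$ and
\begin{equation}
\label{eq:cutoff}
\abs{\partial^\alpha\chi_\nu}\le C(C\nu)^{\abs\alpha-1}
\quad\text{for }1\le\abs\alpha\le\nu+1.
\end{equation}
They are obtained by convolving the functions of~\cite[Theorem~1.4.2]{Hor} with a fixed mollifier. We call them cut-offs of order $\nu$.

\subsection{Geodesic X-ray transforms}

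For a maximal unit speed geodesic $\gamma\colon[0,\tau]\to M$, consider the equations
\[
\dot u+\A(\gamma,\dot\gamma)u=f(\gamma,\dot\gamma),\quad u(0)=0,
\qquad
\dot R+\A(\gamma,\dot\gamma)R=0,\quad R(0)=\Id.
\]
By Fubini's theorem they make sense for almost every $\gamma$. The attenuated X-ray transform is $I_\A f(\gamma)=u(\tau)$, and the non-abelian X-ray transform of $\A$ is $R(\tau)$. The solutions define functions $u\in L^2(SM)$ and $R_\A\in L^\infty(SM)$, and $(X+\A)u=f$ holds in the sense of distributions.

We often use the following form of uniqueness. Let $Y$ be a $C^1$ vector field and $H$ a bounded matrix function. Suppose that $w\in L^2$ solves $Yw+Hw=0$ near a compact piece of an orbit and vanishes near one point of it. Then $w$ vanishes near the whole piece, since in flow coordinates the equation is a linear ODE. We refer to this as \emph{transport uniqueness}.

\subsection{Non-smooth operators and symbols}
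\label{sec:symbols}

Single out one coordinate $t$ on the manifold and call the others $y$. Let $w$ be a function on the tangent bundle that is homogeneous of degree $k$ in $v$, and restrict it to the vectors $v=\partial_t+\zeta\cdot\partial_y$. By Euler's identity,
\begin{equation}
\label{eq:chart}
Xw=\bigl(X_0+F\cdot\partial_\zeta-k\Gamma^t(v,v)\bigr)w,
\end{equation}
where
\[
X_0=\partial_t+\zeta\cdot\partial_y,
\qquad
F=\zeta\,\Gamma^t(v,v)-\Gamma^y(v,v),
\]
and $\Gamma$ denotes the Christoffel symbols. This leads to the following class.

\begin{definition}
A \emph{model operator} is an operator $L=X_0+F\cdot\partial_\zeta+H$, where $F$ is a real vector and $H$ a matrix, and both are polynomials in $\zeta$ of degree at most $5$. It has \emph{size $\delta$} if the coefficients of $F$ are bounded by $\delta$ in $W^{1,\infty}(\R^n)$ and those of $H$ are bounded by $\delta$ in $L^\infty(\R^n)$. Its \emph{orbits} are those of $X_0+F\cdot\partial_\zeta$.
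\end{definition}

Coefficients given near $x=0$ are extended to $\R^n$ by a cut-off. Let $S$ be a fixed positive diagonal matrix. The substitution
\begin{equation}
\label{eq:dilation}
t=\sigma t',\qquad y=\sigma Sy',\qquad\zeta=S\zeta'
\end{equation}
turns $\sigma L$ into a model operator of size $O(\sigma)$. If the coefficients of $F$ are $C^2$, as they are in~\eqref{eq:chart}, the new ones are also $O(\sigma)$ in $W^{2,\infty}$.

On the Fourier side $\zeta$ becomes $i\partial_\eta$. Let $S^s$ be the class of polynomials $a=\sum a_\alpha(x,\eta)\zeta^\alpha$ of bounded degree such that
\[
\abs{\partial_\eta^\beta a_\alpha}\le C_\beta\Lambda^{s-\abs\beta}\quad\text{for }\abs t\le1,
\]
uniformly in all parameters. No regularity in $x$ is required. We write $a\in S^s_1$ if also $\nabla_xa\in S^s$. Put $\Op(a)=\sum a_\alpha(i\partial_\eta)^\alpha$ and $\Psi^s=\Op(S^s)$. For $a\in S^s$ and $b\in S^{s'}$ the Leibniz rule gives
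\[
\Op(a)\Op(b)-\Op(ab)\in\Psi^{s+s'-1},
\qquad
\Op(a)^*-\Op(a^*)\in\Psi^{s-1}.
\]
For a real scalar symbol $a$ we write $[a]$ for the symmetric part of $\Op(a)$. A factor $\delta$ in front of a class means that the constants are $O(\delta)$.

\section{Regularity for the transport equation}

We first prove one weighted estimate for model operators. It is then used three times: to pass from $L^2$ to $H^1$, from $H^1$ to analytic, and from analytic to polynomial.

\subsection{A weighted Pestov estimate}

Fix $0<\kappa\le1/16$ and put $\rho=(1+\kappa t^2)\Lambda^2$. Let $L$ be a model operator of size $\delta$. Let $G$ be a real scalar polynomial in $\zeta$ of degree at most $5$, with coefficients bounded by $\delta$ in $W^{1,\infty}$. We consider two kinds of weights $\phi=\Theta(\rho)$ and operators $P$.
\begin{enumerate}
\item[(a)] $\Theta(\rho)=\lambda\theta(\rho/\lambda^2)$ and $P=L+i\lambda G$. Here $\theta$ is a fixed smooth non-decreasing function with $\theta'$ compactly supported.
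\item[(b)] $\Theta(\rho)=\frac j2\log\rho-\frac12\log(1+\eps\rho)$ and $P=L+(j-1)G$. Here $j$ is an integer with $1\le j\le\lambda$, and $\eps>0$.
\end{enumerate}
Constants in this subsection depend only on $n$, $\kappa$ and $\theta$.

The coefficients of $P$ grow in $\zeta$, and $e^\phi$ need not preserve supports in $\zeta$. The following weighted Bernstein inequality shows that this does no harm.

\begin{lemma}
\label{lma:bernstein}
Let $U$ be smooth with compact support in $\{\abs t<1,\ \abs\zeta<3\}$, and put $V=e^\phi\hat U$. Then $\norm{\Lambda^s\partial_\eta^\alpha V}\le C_\alpha\norm{\Lambda^sV}$ for $s=0,1$ and all $\alpha$.
\end{lemma}

\begin{proof}
Freeze $x$ and all but one component of $\eta$. Then $\phi$ is a function on $\R$, and $\hat U$ is the restriction of an entire function $h$. In both cases $\abs{\phi'}\le C$, $\abs{\phi''}\le C/\lambda$ and $\abs{\phi(\eta+q)-\phi(\eta)}\le C\lambda\log(2+\abs q/\lambda)$. If $\Pi_b$ is the Poisson integral at height $b>0$, it follows that
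\[
\abs{\Pi_b\phi(\eta)-\phi(\eta)}
\le\frac b\pi\int_0^\infty\frac{\abs{\phi(\eta+q)+\phi(\eta-q)-2\phi(\eta)}}{q^2}\,\der q\le Cb.
\]
The function $e^{3iz}h(z)$ is bounded in the upper half-plane, so $\log\abs{h(\,\cdot+ib)}\le3b+\Pi_b\log\abs h$. Jensen's inequality gives
\[
e^{2\Pi_b\phi}\abs{h(\,\cdot+ib)}^2\le e^{6b}\,\Pi_b\bigl(e^{2\phi}\abs h^2\bigr).
\]
We integrate this over $\R$ and argue in the same way in the lower half-plane. This yields $\norm{e^\phi h(\,\cdot+ib)}_{L^2}\le C\norm{e^\phi h}_{L^2}$ for $\abs b\le1$. Cauchy's formula on unit circles then gives $\norm{e^\phi h'}_{L^2}\le C\norm{e^\phi h}_{L^2}$.

The derivative $h'$ is the Fourier transform of a function with the same support, so the estimate can be iterated. All $\eta$-derivatives of $\phi$ are bounded, and the case $s=0$ follows. For $s=1$ we apply that case to $\lambda U$ and $\partial_\zeta U$.
\end{proof}

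\begin{proposition}
\label{prop:pestov}
There are $\delta,C>0$ such that in both cases \textup{(a)} and \textup{(b)}
\begin{equation}
\label{eq:pestov}
\norm{\Lambda e^\phi\hat U}+\norm{e^\phi\partial_y\hat U}\le C\norm{\Lambda e^\phi\widehat{PU}}.
\end{equation}
This holds for all $U$ with compact support in $\{\abs t<1,\ \abs\zeta<3\}$ such that $U$ and $PU$ are in $\HH^1$ in case \textup{(a)}, and in $\HH^j$ in case \textup{(b)}.
\end{proposition}

\begin{proof}
By Friedrichs' lemma, the commutator of a Lipschitz vector field with a mollifier tends to zero strongly on $L^2$. We apply this to $X_0+F\cdot\partial_\zeta$ and to its $\zeta$-derivatives. It shows that the mollifications of $U$ converge in the graph norm of $P$ on $\HH^1$ or $\HH^j$. We may therefore assume that $U$ is smooth. Put $V=e^\phi\hat U$ and $\mathcal N=\norm{\Lambda V}+\norm{\partial_yV}$.

Let $\omega=\Theta'(\rho)$. In both cases $\omega\ge0$ and $\omega\in S_1^{-1}$. In case (b) we have $2\rho\omega=j-\eps\rho/(1+\eps\rho)$, so $(j-1)/\omega\in S^2_1$ when $j\ge2$. Conjugation by $e^\phi$ replaces $\zeta$ by $\zeta-i\omega\nabla_\eta\rho$. It replaces $X_0$ by $X_0-\omega B_0$, where
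\[
B_0=[X_0,\rho]=\partial_t\rho+i\nabla_\eta\rho\cdot\partial_y
\]
is symmetric.

Let $w=F\cdot\eta+\lambda G$ in case (a) and $w=F\cdot\eta$ in case (b). This is a real polynomial in $\zeta$. Evaluated at $\zeta-i\omega\nabla_\eta\rho$, it therefore has real part in $\delta S^1_1$ and imaginary part in $\omega\,\delta S^2_1$. In case (b) the term $(j-1)G$, evaluated at the same point, has real part in $\omega\,\delta S_1^2$ and imaginary part in $\delta S^1_1$. Hence there are real symbols $w_1\in\delta S^1_1$ and $w_2\in\delta S^2_1$ such that
\[
P_\phi:=e^\phi Pe^{-\phi}=T-\omega B+E,
\]
where
\[
T=X_0+i[w_1],\qquad B=B_0+[w_2],\qquad E\in\delta\Psi^0.
\]
The matrix $H$ enters only through $E$. Since $T$ is skew-symmetric and $B$ is symmetric,
\begin{equation}
\label{eq:identity}
-2\re\ip{P_\phi V}{BV}=\ip{[T,B]V}{V}+2\ip{\omega BV}{BV}-2\re\ip{EV}{BV}.
\end{equation}

The second term on the right is non-negative. If $\xi$ is the variable dual to $y$, then $[X_0,B_0]$ is multiplication by
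\[
2\kappa\Lambda^2-8\kappa t\,\xi\cdot\eta+2(1+\kappa t^2)\abs\xi^2\ge\kappa\Lambda^2+\abs\xi^2.
\]
The other three commutators in $[T,B]$ involve at most one $x$-derivative of $w_1$ or $w_2$, and they belong to $\delta\Psi^2+\delta\Psi^1\partial_y$. By Lemma~\ref{lma:bernstein}, applied to $U$ and $\partial_yU$, they contribute at most $C\delta\mathcal N^2$. The same lemma gives $\norm{\Lambda^{-1}BV}\le C\mathcal N$ and $\norm{\Lambda EV}\le C\delta\mathcal N$. Thus~\eqref{eq:identity} implies
\[
(\kappa/2-C\delta)\mathcal N^2\le C\norm{\Lambda P_\phi V}\,\mathcal N,
\]
which is~\eqref{eq:pestov} for small $\delta$.
\end{proof}

\subsection{From square integrable to analytic}

The first derivative is gained with a regularizing operator. We invert a first order system for this purpose, so that commuting with it costs only one derivative of $F$ and none of $H$.

\begin{lemma}
\label{lma:h1}
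There is $\delta>0$ with the following property. Let $L$ have size $\delta$ and let $U\in L^2$ have compact support in $\{\abs t<1,\ \abs\zeta<1\}$. If $LU\in\HH^1$, then $U\in\HH^1$ and $\partial_yU\in L^2$.
\end{lemma}

\begin{proof}
Cut off $F$ and $H$ in the region $\abs\zeta>2$, and write $L=Y+H$. Let $e_1,\dots,e_{2d}$ be anticommuting Hermitian matrices with $e_i^2=1$, acting on an auxiliary space, and tensor $U$ with a unit vector of that space. For $0<\eps\le1$ put
\[
\mathsf D=\sum_{i=1}^d\bigl(\delta^{-1/2}e_i\partial_{y_i}+e_{d+i}\partial_{\zeta_i}\bigr),
\qquad J=(1+\eps\mathsf D)^{-1},\qquad W=JU.
\]
The operator $\mathsf D$ is skew-adjoint and $\mathsf D^2=\delta^{-1}\Delta_y+\Delta_\zeta$. Therefore
\begin{equation}
\label{eq:J}
\norm J_{\HH^1\to\HH^1}\le1,\quad
\norm{\eps J}_{L^2\to\HH^1}\le1,\quad
\norm{\eps J\partial_{y_i}}_{\HH^1\to\HH^1}\le\delta^{1/2},
\end{equation}
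and $\mathcal N=\norm W_{\HH^1}+\norm{\partial_yW}$ is finite. From $U=(1+\eps\mathsf D)W$ we get
\[
YW=J(LU)-J(HW)-\eps J(H\mathsf DW)+\eps J[\mathsf D,Y]W.
\]
Here $[\mathsf D,Y]=\sum e_{d+i}\partial_{y_i}+(\mathsf DF)\cdot\partial_\zeta$ and $\abs{\mathsf DF}\le C\delta^{1/2}$. Also $\norm{H\mathsf DW}\le C\delta^{1/2}\mathcal N$. So~\eqref{eq:J} gives
\[
\norm{LW}_{\HH^1}\le\norm{LU}_{\HH^1}+C\delta^{1/2}\mathcal N.
\]

Let $\chi(y,\zeta)$ be a cut-off supported in $\abs\zeta<2$ and equal to $1$ near $\supp U$. Away from the origin the kernel of $J$ is smooth and decays exponentially at the scale $\eps$. Hence $W$ and its derivatives in $(y,\zeta)$ are bounded in $L^2$ on $\supp(1-\chi)$, uniformly in $\eps$. We apply Proposition~\ref{prop:pestov} to $\chi W$ in case (a), with $\theta=0$, $G=0$ and $\lambda=1$. It gives $\mathcal N\le C_U+C\delta^{1/2}\mathcal N$, where $C_U$ does not depend on $\eps$. For small $\delta$ we absorb the last term and let $\eps\to0$.
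\end{proof}

We now gain one derivative in $\zeta$ at a time and keep track of the constants. Smooth cut-offs do not commute with the flow. The resulting errors are damped by Gaussians and absorbed by a covering argument.

\begin{lemma}
\label{lma:analytic}
There is $\delta>0$ with the following property. Let $L$ have size $\delta$, and let the coefficients of $F$ be bounded by $\delta$ in $W^{2,\infty}$. Let $\mathcal T\subset\{\abs\zeta<1\}$ be the union of the orbits, for $\abs t<1$, through an open ball in $\{t=0\}$. Suppose that $u\in L^2(\mathcal T)$ vanishes for $\abs t>3/4$ and that $Lu=f$ in $\mathcal T$, where $f$ is a polynomial in $\zeta$ with coefficients in $L^2(\R^n)$. Then near each point of $\mathcal T$ the function $u$ is real analytic in $\zeta$ with values in $H^1_x$.
\end{lemma}

\begin{proof}
Apply Lemma~\ref{lma:h1} to $\chi u$, where $\chi$ is a $C^1$ cut-off that is constant along the orbits. After replacing the ball by a smaller ball $\mathcal O$ of radius at most $1$, we have $u,\partial_\zeta u\in L^2(\mathcal T)$. In this proof $C$ depends only on $n$, and $C_f$ may depend also on $f$.

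\emph{Step 1: coordinates along an orbit.}
For $c\in\mathcal O$ let $(y_c(t),\zeta_c(t))$ be the orbit through $c$. Put $r=r(c)=\dist(c,\partial\mathcal O)/10$ and
\[
\tilde y=\frac{y-y_c(t)}r,\qquad
\tilde\zeta=\frac{\zeta-\zeta_c(t)}r,\qquad
Q_c=\abs{\tilde y-t\tilde\zeta}^2+\abs{\tilde\zeta}^2.
\]
For small $\delta$, Gr\"onwall's inequality shows that on the orbit through $c'$ the value of $Q_c^{1/2}$ is within a factor $2$ of $\abs{c'-c}/r$. In particular $\{Q_c\le4\}\subset\mathcal T$. In the new variables $L$ is again a model operator, with
\[
\tilde F=r^{-1}\bigl(F(t,y_c+r\tilde y,\zeta_c+r\tilde\zeta)-F(t,y_c,\zeta_c)\bigr).
\]
On the relevant set $\abs{\tilde y}\le5$ it has size $C\delta$, uniformly in $c$. The bound on $\partial_t\tilde F$ is where the second derivatives of $F$ are used. Note that $X_0Q_c=0$ in these variables.

\emph{Step 2: the norms.}
Fix $k\ge1$ and take $\lambda=k$. Let $\chi$ be a cut-off of order $k+d+2$ on $\R^{2d}$ that equals $1$ on the unit ball and is supported in the ball of radius $2$. Put
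\[
\chi_c=\chi(\tilde y-t\tilde\zeta,\tilde\zeta),
\qquad
\chi_c^\flat=\chi(8(\tilde y-t\tilde\zeta),8\tilde\zeta).
\]
For $\eps\ge0$ define $\Lambda_r=(k^2+r^2\abs\eta^2)^{1/2}$ and
\[
\norm w_c=\norm{\Lambda_r^k(1+\eps r^{-2}\Lambda_r^2)^{-1/2}\hat w},
\qquad
\mathcal S_k(\eps)=\sup_{c\in\mathcal O}\norm{\chi_c^\flat u}_c.
\]
Say that a function $a$ \emph{has bound $\mathsf a$} if it is supported in $\{Q_c\le4\}$ and $\abs{\partial_{\tilde\zeta}^\alpha a}\le\mathsf a(Ck)^{\abs\alpha}$ for $\abs\alpha\le k+d+1$. We claim that then
\begin{equation}
\label{eq:multiplier}
\norm{aw}_c\le\mathsf aC^k\norm w_c
\quad\text{and}\quad
\norm{au}_c\le\mathsf aC^k\mathcal S_k(\eps).
\end{equation}

The values of the weight in $\norm{\,\cdot\,}_c$ at $\eta$ and $\eta'$ differ by a factor of at most $(1+r\abs{\eta-\eta'}/k)^k$. The Fourier transform of $a$ in $\tilde\zeta$ is bounded by $\mathsf aC^k(1+\abs{\tilde\eta}/k)^{-k-d-1}$. So the first estimate follows from Young's inequality. For the second, choose an $r/40$-net $c_1,c_2,\dots$ in the ball of radius $4r$ about $c$. The number of points is bounded in terms of $n$, and $0.6\,r\le r(c_i)\le1.4\,r$. The sets $\{\chi^\flat_{c_i}=1\}$ cover $\{Q_c\le4\}$, so
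\[
au=\sum_i\Bigl(a\prod_{l<i}(1-\chi^\flat_{c_l})\Bigr)\chi^\flat_{c_i}u.
\]
We apply the first estimate to each term and use $\norm{\,\cdot\,}_c\le C^k\norm{\,\cdot\,}_{c_i}$.

\emph{Step 3: the iteration.}
We have $\mathcal S_1(0)<\infty$ because $u,\partial_\zeta u\in L^2(\mathcal T)$. Let $k\ge2$ and assume that $\mathcal S_{k-1}(0)<\infty$. Then $u$ is locally in $\HH^{k-1}$. For $\eps>0$ the weight of order $k$ is at most $\eps^{-1/2}\Lambda_r^{k-1}$, so~\eqref{eq:multiplier} at the level $k-1$ shows that $\mathcal S_k(\eps)<\infty$.

Let $\ell\ge1$ be a constant to be chosen and put $U=e^{-\ell kQ_c}\chi_cu$. Then
\[
P:=e^{-\ell kQ_c}Le^{\ell kQ_c}=L+kG,\qquad G=\ell\,\tilde F\cdot\partial_{\tilde\zeta}Q_c,
\]
and
\[
PU=e^{-\ell kQ_c}\chi_cf+e^{-\ell kQ_c}(\tilde F\cdot\partial_{\tilde\zeta}\chi_c)\,u.
\]
On a fixed small complex neighbourhood in $\tilde\zeta$ of a point of $\{Q_c\le4\}$, the polynomial $Q_c$ changes by at most $1/16$. Cauchy's estimates therefore give the following bounds:
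\begin{itemize}
\item $e^{\ell kQ_c}\chi_c^\flat$ and $e^{-\ell kQ_c}\chi_c$ have bound $Ce^{\ell k/8}$;
\item $e^{-\ell kQ_c}\tilde F\cdot\partial_{\tilde\zeta}\chi_c$ has bound $Ce^{-\ell k/2}$, since $Q_c\ge1$ on its support.
\end{itemize}
We apply Proposition~\ref{prop:pestov} in the new variables, in case (b), with $\kappa=1/16$, $j=k-1$ and $\eps r^{-2}$ in place of $\eps$. The extra term $2G$ is included in $H$. This is allowed if $\ell\delta$ is small. The weight $\Lambda e^\phi$ is within a factor $C^k$ of the weight in $\norm{\,\cdot\,}_c$. Together with~\eqref{eq:multiplier} we obtain
\[
\norm{\chi_c^\flat u}_c
\le C^ke^{\ell k/8}\norm{PU}_c
\le C^ke^{-3\ell k/8}\mathcal S_k(\eps)+e^{\ell k/4}(C_fk)^k.
\]
Fix $\ell$ so that $Ce^{-3\ell/8}\le1/2$, and then fix $\delta$. We take the supremum over $c$, absorb the first term and let $\eps\to0$. This gives $\mathcal S_k(0)\le(C_fk)^k$, and completes the induction.

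It follows that $\norm{PU}_c\le(C_fk)^k$. The second term in~\eqref{eq:pestov} then gives $\norm{\Lambda_r^{k-1}\partial_y\hat U}\le r^{-1}(C_fk)^k$. On the set $\{Q_c<1/64\}$, which does not depend on $k$, we conclude that
\[
\norm{\partial_\zeta^\alpha u}_{L^2}+\norm{\partial_\zeta^\alpha\partial_yu}_{L^2}\le C_{f,c}^{\abs\alpha+1}\alpha!
\]
for all $\alpha$. The equation gives the same bounds for $\partial_tu$. Analyticity follows by Sobolev embedding in $\zeta$.
\end{proof}

\subsection{From analytic to polynomial}

Write $\zeta=(\zeta_1,\zeta'')$. The variable $\zeta''$ is absent when $n=2$. The next lemma continues a solution from a circle in the $\zeta_1$-plane to the disc inside it. The obstruction to the continuation is an analytic functional that solves the homogeneous transport equation. We show that it is an $L^2$ function on the real axis, so that transport uniqueness applies to it.

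\begin{lemma}
\label{lma:moments}
Let $L$ be a model operator, of any size, in which $F$ has degree at most $3$ and $C^1$ coefficients. Let $B$ be a neighbourhood of $0\in\R^n$. Let $u$ be a holomorphic function of $\zeta$ with values in $H^1(B)$, defined near $\{\abs{\zeta_1}=r_1,\ \abs{\zeta''}\le r_2\}$. Suppose that $Lu$ is a polynomial in $\zeta$, and that $u(x,\cdot)$ is a polynomial whenever $t<\abs y^2$. Then for almost all $x$ near $0$
\[
\oint_{\abs s=r_1}s^ju(x,s,\zeta'')\,\der s=0
\quad\text{for all }j\ge0\text{ and }\abs{\zeta''}\le r_2.
\]
\end{lemma}

\begin{proof}
Let $R=300$ and $R_2=R+\frac14$. Choose $\kappa$ with $(1+\kappa)(1+R^2)<1+R_2^2$. Choose $\theta$ equal to $-1$ below the first of these two numbers and to $0$ above the second. Case (a) of Proposition~\ref{prop:pestov} then gives
\begin{equation}
\label{eq:plateau}
\lambda\norm{1_{\abs\eta\ge R_2\lambda}\hat U}
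\le C\norm{1_{\abs\eta\ge R\lambda}\Lambda\widehat{PU}}+Ce^{-\lambda}\norm{\Lambda\widehat{PU}}.
\end{equation}

In Step 2 we find a constant $c>0$ that depends only on $n$. Let $\epsilon=\min(c/4,1/10)$. By the substitution~\eqref{eq:dilation} we arrange that $r_1=\epsilon$ and $r_2=10$, and then that $L$ has arbitrarily small size. All contour integrals below vanish where $t<\abs y^2$ in the original variables. For small $\sigma$ they are therefore supported, in the region $t\le1$, in a compact subset of $B\cap\{t\ge0\}$, and we extend them by zero. Our aim is to show that
\[
\hat\mu(x,\tau,\zeta'')=\oint e^{-i\tau s}u(x,s,\zeta'')\,\der s
\]
vanishes for $x$ near $0$. From now on $C$ may depend on $u$, but not on $\lambda$.

\emph{Step 1: an approximate solution.}
Put
\[
E(z)=e^{i\lambda z-\lambda z^2/2},\qquad
\mathcal K(z)=\frac{E(z)-1}z,\qquad
U_1=\oint\mathcal K(\zeta_1-s)u(x,s,\zeta'')\,\der s.
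\]
Convolution with the entire function $\mathcal K$ commutes with derivatives and annihilates the polynomial $Lu$. Commuting it with a polynomial coefficient produces a factor $\zeta_1-s$. Hence
\[
LU_1=\oint\bigl(E(\zeta_1-s)-1\bigr)b(x,\zeta,s)\,\der s,
\]
where $b$ is built from $u$, $\partial_yu$, $\partial_\zeta u$ and divided differences of the coefficients of $L$. The function $b$ is holomorphic in $(\zeta,s)$ with values in $L^2_x$, and it does not depend on $\lambda$.

Define
\[
\beta=R+\tfrac12-t-\zeta''\cdot\zeta'',\qquad Z=y_1+\beta\zeta_1.
\]
Then $X_0Z=0$, so $P:=e^{-i\lambda Z}Le^{i\lambda Z}=L+i\lambda F\cdot\partial_\zeta Z$ is an operator as in case (a). Let $\chi=\chi_0(t)\chi_1(\zeta_1)\chi_2(\zeta'')$. Here $\chi_0$ equals $1$ on $[0,3/4]$ and is supported in $(-1,1)$. The factors $\chi_1$ and $\chi_2$ are cut-offs of order $\nu=\lfloor a\lambda\rfloor$, equal to $1$ on the unit ball and supported in the ball of radius $2$. The constant $a\in(0,1)$ is chosen below. For $U=\chi e^{-i\lambda Z}U_1$ we have
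\begin{equation}
\label{eq:PU}
PU=e^{-i\lambda Z}\bigl(\chi LU_1+(\partial_t\chi+F\cdot\partial_\zeta\chi)U_1\bigr).
\end{equation}

\emph{Step 2: the right-hand side of~\eqref{eq:plateau} is $O(\lambda)$.}
Two terms of~\eqref{eq:PU} are harmless. One is the term containing $\oint b\,\der s$. The other is the term in which $\chi_1$ is differentiated. On its support $\abs{\zeta_1}\ge1$, so $E(\zeta_1-s)$ is exponentially small, and $U_1$ and $\partial_\zeta U_1$ are bounded in $L^2$. By~\eqref{eq:cutoff}, both terms contribute $O(\lambda)$ to $\norm{\Lambda\widehat{PU}}$.

Each remaining term has the form $\tilde\chi h$, where $\tilde\chi$ is $\chi$ or one of its first derivatives and $h$ is holomorphic in $\zeta$. Let $(x,\zeta)\in\supp\tilde\chi$ with $t\ge0$, and let $z\in\C^d$ with $\abs z\le1$. For $\abs s=\epsilon$ we have
\begin{align*}
\abs{E(\zeta_1+z_1-s)}&\le\exp\lambda\bigl(2\epsilon-\im z_1+\abs z^2\bigr),\\
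\abs{e^{-i\lambda Z(x,\zeta+z)}}&\le\exp\lambda\bigl((\beta,-2\zeta_1\zeta'')\cdot\im z+C_0\abs z^2\bigr),
\end{align*}
and $\abs{\mathcal K}\le C\lambda\max(1,\abs E)$. Here and below $C_0$ depends only on $n$. The part of the exponent that is linear in $z$ is thus $\lambda(\beta-\iota,-2\zeta_1\zeta'')\cdot\im z$, with $\iota\in\{0,1\}$.

In the term containing $\oint Eb\,\der s$ we have $\iota=1$ and $\beta\le R+\frac12$. Where $\chi_0$ or $\chi_2$ is differentiated we have $\beta\le R-\frac14$. In all cases $0\le\beta-\iota\le R-\frac14$ and $\abs{2\zeta_1\zeta''}\le8$. Since $(R-\frac14)^2+64\le R_1^2$ for $R_1=R-\frac18$, we get
\[
\abs{h(x,\zeta+z)}\le\mathsf m(x)\,\lambda\exp\lambda\bigl(2\epsilon+R_1\abs z+C_0\abs z^2\bigr)
\]
with some $\mathsf m\in L^2(\R^n)$ that does not depend on $\lambda$.

Let $e\in\R^d$ be a unit vector and $j\le\nu$. Cauchy's estimate on a disc of radius $j/(R_1\lambda)$ and Stirling's formula give
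\[
\abs{(e\cdot\partial_\zeta)^jh}\le C\mathsf m\lambda^2e^{2\epsilon\lambda}(R_1e^{C_0a}\lambda)^j.
\]
By~\eqref{eq:cutoff} and the Leibniz rule,
\[
\abs{(e\cdot\partial_\zeta)^\nu(\tilde\chi h)}\le C\mathsf m\lambda^2e^{2\epsilon\lambda}\bigl((R_1e^{C_0a}+C_0a)\lambda\bigr)^\nu.
\]
Fix $a$ so that $R_1e^{C_0a}+C_0a\le R-\frac1{16}$, and put $c=a\log\bigl(R/(R-\frac1{16})\bigr)$. Taking $e=\eta/\abs\eta$, we find
\[
\abs{\widehat{\tilde\chi h}}\le C\mathsf m\lambda^2e^{2\epsilon\lambda}\bigl((R-\tfrac1{16})\lambda/\abs\eta\bigr)^\nu.
\]
For large $\lambda$ it follows that
\[
\norm{1_{\abs\eta\ge R\lambda}\Lambda\widehat{\tilde\chi h}}\le C\lambda^Ce^{(2\epsilon-c)\lambda}\le C.
\]
We also have $\norm{\Lambda\widehat{PU}}\le C\lambda^Ce^{2\epsilon\lambda}$. Therefore~\eqref{eq:plateau} gives
\begin{equation}
\label{eq:bounded}
\norm{1_{\abs\eta\ge R_2\lambda}\hat U}\le C.
\end{equation}

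\emph{Step 3: $\hat\mu$ is square integrable.}
By~\eqref{eq:bounded} and Plancherel's theorem in $\zeta''$, the Fourier transform of $U$ in $\zeta_1$ alone is bounded in $L^2(\{\eta_1\le-R_2\lambda\})$. Consider the set
\[
\mathcal Q=\{(x,\zeta''):t\ge0,\ t+\abs{\zeta''}^2\le1/8\}.
\]
Over $\mathcal Q$ the function $U$ differs from $e^{-i\lambda Z}U_1$ by a function bounded in $L^2$, because $\abs{\mathcal K(\zeta_1-s)}\le C/\abs{\zeta_1}$ for real $\abs{\zeta_1}\ge1$. Also $\beta\ge R_2+\frac18$ on $\mathcal Q$. Multiplication by $e^{-i\lambda Z}$ shifts the frequency by $-\lambda\beta$. So the Fourier transform of $U_1$ in $\zeta_1$ is bounded in $L^2(\mathcal Q\times(0,\lambda/8))$.

By a shift of the contour, this Fourier transform is $\hat{\mathcal K}(\tau)\hat\mu(x,\tau,\zeta'')$. From $z\mathcal K=E-1$ we get, for $0<\tau<\lambda$,
\[
\abs{\hat{\mathcal K}(\tau)}=\int_\tau^\infty\sqrt{2\pi/\lambda}\,e^{-(q-\lambda)^2/2\lambda}\,\der q\ge\pi.
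\]
Letting $\lambda\to\infty$ we obtain $\hat\mu\in L^2(\mathcal Q\times\R_+)$. The reflection $(y_1,\zeta_1)\mapsto(-y_1,-\zeta_1)$ preserves the hypotheses, so the same holds on $\mathcal Q\times\R_-$.

\emph{Step 4: $\hat\mu$ vanishes.}
The function $\hat\mu$ is entire of exponential type at most $\epsilon$ in $\tau$. By the Paley--Wiener theorem it is the Fourier transform in $\zeta_1$ of an $L^2$ function $\mu(x,\zeta)$, defined for $t<1/16$ and $\abs{\zeta''}<1/4$. This function is supported in $\abs{\zeta_1}\le\epsilon$ and vanishes for $t<0$. For polynomials $q$ we have $\int q\mu\,\der\zeta_1=\oint qu\,\der s$. So $L\mu$ has compact support in $\zeta_1$ and annihilates all polynomials in $\zeta_1$, and hence $L\mu=0$.

Since $L$ has small size, an orbit through a point with $0\le t<1/16$, $\abs{\zeta_1}\le1$ and $\abs{\zeta''}<1/8$ stays in $\abs{\zeta''}<1/4$ when followed back to negative $t$. By transport uniqueness $\mu=0$ at these points. Thus the moments of $u$ vanish for $t<1/16$ and small real $\zeta''$. By analyticity they vanish for all $\zeta''$.
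\end{proof}

\section{Proofs of main theorems}

We first combine the lemmas of the previous section to prove the local result. We then construct the hypersurfaces that carry it across a simple manifold.

\begin{proof}[Proof of Theorem~\ref{thm:regularity}]
Choose smooth coordinates with $x_0=0$ and $v_0=\partial_1$. Since $\psi\in C^2$ and $\der\psi(v_0)=0$, we can also arrange that near the origin
\[
\{\psi\ge0\}\subset\{x^n\ge(x^1)^2+\dots+(x^{n-1})^2\}.
\]
Write $u=u_1+u_2$, where $u_1$ has parity $(-1)^{m-1}$ in $v$ and $u_2$ has the opposite parity. Extend $u_1$ and $u_2$ as homogeneous functions of degrees $m-1$ and $m-2$. Write $f=f_1+f_2$ with homogeneous polynomials of degrees $m$ and $m-1$. In a conic neighbourhood of $(0,v_0)$ we then have
\begin{equation}
\label{eq:system}
(X+A)u_1+\abs v_g^2\Phi u_2=f_1,\qquad(X+A)u_2+\Phi u_1=f_2.
\end{equation}
By~\eqref{eq:chart}, for any choice of the coordinate $t$ this is an equation for $\mathbf u=(u_1,u_2)$ with a model operator and a polynomial right-hand side. Over $\{\psi<0\}$ the function $\mathbf u$ is a polynomial in $v$.

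First take $t=x^1$, and apply~\eqref{eq:dilation} with $S=\Id$ and small $\sigma$. The geodesic with initial velocity $v_0$ lies in $\{\psi<0\}$ for $0<\abs t\le1$. So a thin tube $\mathcal T$ about its orbit lies over $\{\psi<0\}$ for $1/2\le\abs t\le3/4$. Let $\chi_0(t)$ equal $1$ for $\abs t\le1/2$ and vanish for $\abs t\ge3/4$. Then $L(\chi_0\mathbf u)$ is a polynomial in $\zeta$ on $\mathcal T$, and Lemma~\ref{lma:analytic} applies to $\chi_0\mathbf u$.

Return to the original coordinates and write $v=(v^1,v')$. By homogeneity, $\mathbf u$ extends holomorphically to a complex cone $\{\abs{v'}<r\abs{v^1}\}$, with values in $H^1(B)$ for some neighbourhood $B$ of $0$. The system~\eqref{eq:system} holds on this cone by analyticity. A component of homogeneity $k$ has an expansion
\[
\sum_{j\ge0}(v^1)^{k-j}p_j(x,v'),
\]
where $p_j$ is a homogeneous polynomial of degree $j$ with coefficients in $H^1(B)$.

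Now take $t=x^n$, so that $v=(\zeta_1,\zeta'',1)$. These vectors lie in the cone when $\abs{\zeta_1}=2/r$ and $\abs{\zeta''}\le1$. Lemma~\ref{lma:moments} shows that the negative powers of $\zeta_1$ in the expansion vanish for $x$ near $0$. This means that $p_j=0$ for $j>k$. Thus $u_1$ and $u_2$ are homogeneous polynomials with $H^1$ coefficients near $(0,v_0)$, and by parity the same polynomials represent them near $(0,-v_0)$.
\end{proof}

Fix a simple extension $\tilde M=M_s$ and a point $o\in\partial\tilde M$. Let $r=\dist(o,\cdot)$, and call the geodesics from $o$ \emph{radial}. Their velocity is the field $\nabla r$.

\begin{lemma}
\label{lma:exposed}
Let $K\subset M$ be compact and non-empty. There is a radial geodesic such that each neighbourhood of it contains a geodesic $\gamma\colon[t_-,t_+]\to\tilde M^\circ$ with the following properties.
\begin{enumerate}
\item The endpoints of $\gamma$ lie outside $M$, and $\gamma(0)\in K$.
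\item There is $\psi\in C^2(\tilde M^\circ)$ with $\der\psi(\nabla r)>0$ whose minimum over $K$ is attained at $\gamma(0)$.
\item The derivative $(\psi\circ\gamma)'$ vanishes only at $0$, and $(\psi\circ\gamma)''(0)<0$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $e$ be a unit vector tangent to $\partial\tilde M$ at $o$, and put $\alpha(x)=\ip{\exp_o^{-1}x}e/r(x)$. On $\tilde M^\circ$ this is a $C^2$ function with $\nabla\alpha\ne0$ and $\ip{\nabla\alpha}{\nabla r}=0$. Let $M'\subset\tilde M^\circ$ be a compact neighbourhood of $M$. Choose $b>0$ so large that $e^{-br}\abs{\nabla\alpha}^{-2}$ has negative radial derivative on $M'$.

For $\eps>0$ put $\psi_\eps=\alpha-\eps b^{-1}e^{-br}$, and let $x_\eps$ be a minimum point of $\psi_\eps$ on $K$. Let $\gamma_\eps$ be the geodesic through $x_\eps$ with initial velocity
\[
\nabla r-\eps c_\eps\nabla\alpha,\qquad c_\eps=\bigl(e^{-br}\abs{\nabla\alpha}^{-2}\bigr)(x_\eps).
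\]
Then $\der\psi_\eps(\nabla r)>0$ and $(\psi_\eps\circ\gamma_\eps)'(0)=0$. Along a sequence $\eps\to0$ the points $x_\eps$ converge, the numbers $c_\eps$ converge to some $c$, and $\gamma_\eps$ converges to a radial geodesic $\gamma_0$. Choose $t_-<0<t_+$ so that $\gamma_0([t_-,t_+])\subset M'$ and $\gamma_0(t_\pm)\notin M$.

Write $\dot\gamma_\eps=\nabla r+\eps w_\eps$. Since $\nabla_{\nabla r}\nabla r=0$, the geodesic equation becomes $D_tw_\eps=-\nabla_{w_\eps}\nabla r$. Differentiating $\ip{\nabla\alpha}{\nabla r}=0$ shows that $\nabla\alpha$ solves the same linear equation along $\gamma_0$. Hence $w_\eps\to-c\nabla\alpha$ in $C^1([t_-,t_+])$. It follows that
\[
\eps^{-1}(\psi_\eps\circ\gamma_\eps)'
=\ip{\nabla\alpha}{w_\eps}+e^{-br}\bigl(1+\eps\ip{\nabla r}{w_\eps}\bigr)
\longrightarrow\abs{\nabla\alpha}^2\bigl(e^{-br}\abs{\nabla\alpha}^{-2}-c\bigr)
\]
in $C^1([t_-,t_+])$, where the limit is evaluated along $\gamma_0$. By the choice of $b$, the limit vanishes only at $0$ and has negative derivative there. So $\gamma_\eps$ and $\psi_\eps$ have the required properties for small $\eps$ in the sequence.
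\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:injective}]
Call a geodesic of $\tilde M$ \emph{measured} if it misses $M$ or if its intersection with $M$ has an endpoint in $\Sigma$. We first choose $s$ and $o$. Fix $q\in\Sigma$, and let $o\in\partial M_s$ tend to $q$ as $s\to0$. For small $s$, every radial geodesic that meets $M$ first does so in $\Sigma$. Otherwise the initial segments would accumulate to a non-constant geodesic in $\partial M$, which contradicts strict convexity. Fix such $s$ and $o$. Since $\Sigma$ is open, every radial geodesic has a neighbourhood that consists of measured geodesics.

Extend $f$ and $\A$ by zero. Let $u\in L^2(S\tilde M)$ be the solution of $(X+\A)u=f$ that vanishes at the start of each geodesic. By assumption $u=0$ outside $M$ on almost every measured geodesic, in both orientations.

Let $\Omega$ be the set of $x\in\tilde M^\circ$ such that, near $(x,\pm\nabla r)$, the function $u$ agrees with a function of degree $m-1$ with $H^1$ coefficients. This set is open. The local functions patch together to a function $p$ of degree $m-1$ over $\Omega$, with coefficients in $H^1_{\mathrm{loc}}(\Omega)$. Both sides of
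\begin{equation}
\label{eq:potential}
(X+\A)p=f
\end{equation}
are polynomials in $v$, and they agree on an open part of each fibre. So~\eqref{eq:potential} holds everywhere over $\Omega$. The set $\Omega$ contains $\tilde M^\circ\setminus M$, and $p=0$ there. It remains to show that the compact set $K=\tilde M^\circ\setminus\Omega$ is empty. Then $p$ has $H^1$ coefficients supported in $M$, which is the claim.

Suppose that $K\ne\emptyset$. Take $\gamma$ and $\psi$ from Lemma~\ref{lma:exposed}, with $\gamma$ so close to the radial geodesic that all geodesics near $\gamma$ are measured. Let $x_0=\gamma(0)$, let $v_0$ be the direction of $\dot\gamma(0)$, and normalize $\psi(x_0)=0$. Then $\{\psi<0\}\subset\Omega$.

Let $(x,v)$ be close to $(x_0,\pm v_0)$, with $\psi(x)<0$. By property (3), the restriction of $\psi$ to the geodesic through $(x,v)$ first increases and then decreases. So in at least one direction this geodesic stays in $\{\psi<0\}$ until it has left $M$. Near that part of the orbit $u-p$ solves the homogeneous equation, and it vanishes outside $M$. By transport uniqueness $u=p$ near $(x,v)$.

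Theorem~\ref{thm:regularity} now gives a function $p_1$ of degree $m-1$, with $H^1$ coefficients in a neighbourhood $B$ of $x_0$, such that $u=p_1$ near $(x_0,\pm v_0)$. After shrinking $B$, the function $p_1$ solves~\eqref{eq:potential} over $B$, and $p_1=p$ over $B\cap\{\psi<0\}$. Let $x_1\in B$ lie slightly before $x_0$ on the radial geodesic through $x_0$. By property (2) we have $\psi(x_1)<0$, so $u=p=p_1$ near $(x_1,\pm\nabla r)$. By transport uniqueness $u=p_1$ near $(x_0,\pm\nabla r)$. Thus $x_0\in\Omega$, which is a contradiction.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:tensor}]
Apply Theorem~\ref{thm:injective} with $\A=0$ to the function $f_x(v,\dots,v)$. In the identity $f=Xp$ take the parts of parity $(-1)^m$. This replaces $p$ by a homogeneous polynomial of degree $m-1$, and on such polynomials $X$ acts as the symmetrized covariant derivative.
\end{proof}

\begin{proof}[Proof of Corollary~\ref{cor:nonabelian}]
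The matrix function $W=R_\A R_\B^{-1}-\Id$ vanishes at the start of each geodesic and solves
\[
XW+\A W-W\B=\B-\A.
\]
The map $W\mapsto\A W-W\B$ is an attenuation on $\C^{N\times N}$, and the right-hand side has degree $1$. By assumption $W$ also vanishes at the end of almost every geodesic with an endpoint in $\Sigma$. Theorem~\ref{thm:injective} gives a solution $p\in H^1_0(M)$ of the same equation that does not depend on $v$. Extending everything by zero and using transport uniqueness, we get $W=p$.

Thus $U=\Id+p=R_\A R_\B^{-1}$ is bounded with bounded inverse, and $XU+\A U-U\B=0$. The odd and even parts of this equation are $\der U+AU-UB=0$ and $\Phi U=U\Psi$. The first shows that $\der U$ is bounded. So $U$ is Lipschitz, and $U=\Id$ on $\partial M$.
\end{proof}

\end{document}
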